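\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Ellipsoids and annuli]{Ellipsoids, annuli and the strong spherical maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a function on $\R^d$, we consider the largest of its averages over the surfaces of all axis-parallel ellipsoids centered at a point. We prove that for $d\geq 4$ this operator is bounded on $L^p$ if and only if $p>(d+1)/(d-1)$. This is the conjectured range, and it settles the dimensions left open by the theorem of Hickman and Zahl, which gives $p>2$.

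We also find the exact range when only some of the axes vary freely, and when the Euclidean norm is replaced by an $\ell^m$ norm, and we obtain estimates at the critical exponent.

The proof is a second moment argument for thin annuli. The annuli are given oscillating weights, chosen so that their pairwise overlaps split into one-dimensional integrals.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}\label{intro}

Throughout the paper, $|E|$ is the Lebesgue measure of $E\subset\R^d$ and $p'$ is the exponent conjugate to $p$. For $t\in(0,\infty)^d$ and $y\in\R^d$ we write $t\circ y=(t_1y_1,\dots,t_dy_d)$. For $1<m<\infty$, the normalized surface measure on
$$S_m=\{y\in\R^d:|y_1|^m+\dots+|y_d|^m=1\}$$
is denoted by $\sigma_m$.

\begin{definition}
For a Borel function $f$ on $\R^d$, put
\begin{equation}\label{defM}
\cM_mf(x)=\sup_{t\in(0,\infty)^d}\int_{S_m}|f(x-t\circ y)|\,d\sigma_m(y).
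\end{equation}
The operator $\cM=\cM_2$ is the \emph{strong spherical maximal function}.

For $0\leq k\leq d-1$, we define $\cM^{(k)}$ in the same way as $\cM$, with the supremum restricted to $t_{k+1}=\dots=t_d$.
\end{definition}

Thus $\cM f(x)$ is large when $f$ puts much mass on a thin annulus along some axis-parallel ellipsoid centered at $x$. The ellipsoid may change with $x$, and its size and eccentricity are arbitrary. The operators $\cM^{(k)}$ increase with $k$, from the usual spherical maximal function $\cM^{(0)}$ to $\cM^{(d-1)}=\cM$.

\medskip

Stein \cite{St76} for $d\geq3$, and Bourgain \cite{Bo86} for $d=2$, showed that $\cM^{(0)}$ is bounded on $L^p$ exactly when $p>d/(d-1)$. Maximal averages over ellipses were studied by Erdo\u gan \cite{Er}, but $L^p$ bounds for $\cM$ with $p<\infty$ are recent. Lee, Lee and Oh proved them for $p>4$ in the plane \cite{LLO1}, and for $p>2(d+1)/(d-1)$ when $d\geq 3$ \cite{LLO2}. The conjectured range is
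\begin{equation}\label{conj}
p>\frac{d+1}{d-1},
\end{equation}
see \cite{LLO2,HZ}. For $d=2$ it was obtained by Chen, Guo and Yang \cite{CGY}. Hickman and Zahl \cite{HZ} proved boundedness for $p>2$ in every dimension $d\geq3$, which gives \eqref{conj} for $d=3$. To our knowledge, no bound with $p\leq 2$ was available in any dimension.

\medskip

We prove the conjecture in all the remaining dimensions.

\begin{theorem}\label{th1}
Let $d\geq4$. Then $\cM$ is bounded on $L^p(\R^d)$ if and only if $p>\frac{d+1}{d-1}$.
\end{theorem}

This is the case $k=d-1$ of a family of sharp results whose first member, $k=0$, is Stein's theorem. Each free axis costs one half of a dimension.

\begin{theorem}\label{th2}
Let $0\leq k\leq d-1$, and suppose that $N:=d-k/2>2$. Then $\cM^{(k)}$ is bounded on $L^p(\R^d)$ if and only if $p>\frac{N}{N-1}$.
\end{theorem}

For example, ellipsoids of revolution about a fixed direction in $\R^3$ have critical exponent $5/3$.

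\medskip

The answer depends on the norm. As $m$ grows, $S_m$ flattens near the coordinate axes, and for $m>d+1$ these flat points determine the range.

\begin{theorem}\label{th3}
Let $d\geq4$ and $1<m<\infty$. Then $\cM_m$ is bounded on $L^p(\R^d)$ if and only if
$$p>\frac{\max\{d+1,m\}}{d-1}.$$
\end{theorem}

At the critical exponent even the weak type inequality fails, but there is a substitute for indicator functions.

\begin{theorem}\label{th4}
Let $d\geq4$ and $1<m<4$. There is $C>0$ such that for every Borel set $E$ and every $0<\alpha<1$,
\begin{equation}\label{eqend}
|\{\cM_m\one_E>\alpha\}|\leq C\,\alpha^{-\frac{d+1}{d-1}}\,\big(\log(e/\alpha)\big)^{d-3}\,|E|.
\end{equation}
If the supremum in \eqref{defM} is restricted to $\max_i t_i\leq A\min_i t_i$ for a fixed $A$, then \eqref{eqend} holds without the logarithm, with $C$ depending on $A$.
\end{theorem}

Our proof resembles an argument of Buczolich and Seuret \cite[Section 5]{BS}. They show that a planar measure of large enough dimension cannot, around typical points, keep a fixed share of the mass of small discs on very thin annuli. To do so they attach an annulus to each of many points, prove that two annuli with separated centers overlap very little, and sum the pairwise overlaps. This second moment scheme is also that of C\'ordoba \cite{Co} and of Kolasa and Wolff \cite{KW}, and \cite{HZ} rests on a volume bound for the intersection of two ellipsoidal annuli.

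We also sum pairwise overlaps, but volumes of intersections are not enough for us. Averaging over an annulus has norm $1$ on $L^2$, whereas going below $p=2$ calls for a bound that decays with the thickness. We therefore use signed annuli, and write an annulus of thickness $2^{-j}$ as a superposition of the functions
$$\exp\big(i\rho(a_1y_1^2+\dots+a_dy_d^2-r)\big),\qquad|\rho|\sim2^j.$$
For fixed $\rho$, the overlap of two of these is a product of $d$ one-dimensional integrals. Two observations then give the sharp bound. A variable whose coefficient $a_i$ depends on the center contributes $2^{-j/4}$ to the $L^2$ norm, and a variable whose coefficient is fixed contributes $2^{-j/2}$. Moreover, one coefficient can be fixed at no cost by letting $r$ vary instead, because $r$ only enters through a factor of modulus one.

Several ingredients are borrowed. The Fourier representation of a quadric is the one used in the circle method, for instance in \cite{MSW}. The gain $2^{-j/4}$ is a form of Carleson's estimate for the Schr\"odinger equation on the line \cite{Ca}, and multiparameter versions of that estimate appear in \cite{SS}. Applying $TT^*$ to a linearized oscillatory maximal operator is the method of \cite{SW}. The proof of Theorem \ref{th4} uses Bourgain's summation argument \cite{Bo85}. The counterexamples are adaptations of known ones \cite{St76,IS,LLO2}.

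\begin{question}
Can the logarithm in \eqref{eqend} be removed without restricting the eccentricity?
\end{question}

{\bf Application to the mass of thin annuli.}
For $0<h\leq1$, consider the ellipsoidal annulus
$$A(x,t,h)=\{x-t\circ y:\ 1-h<\|y\|_2\leq1\}.$$

\begin{corollary}\label{cor}
Let $d\geq4$ and $f\in L^p_{\rm loc}(\R^d)$ with $p>\frac{d+1}{d-1}$. For almost every $x$,
$$\lim_{\max_it_i\to0}\ \sup_{0<h\leq1}\ \frac1{|A(x,t,h)|}\int_{A(x,t,h)}|f(y)-f(x)|\,dy=0.$$
\end{corollary}

Indeed, this is clear for continuous $f$, and the average of $|f|$ over $A(x,t,h)$ is at most $\cM f(x)$. The corollary follows from Theorem \ref{th1} by localization and density.

\medskip

Here is the plan of the paper.

Section \ref{secL2} contains the decomposition into thin annuli and the main $L^2$ estimate.

In Section \ref{sec12} we deduce Theorems \ref{th1} and \ref{th2}.

Theorems \ref{th3} and \ref{th4} are proved in Sections \ref{sec3} and \ref{sec4}.

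In Section \ref{seclim} we discuss the limits of the method, and show that Theorem \ref{th1} fails if the axes may rotate.

\section{Lemma \ref{lemover} and the $L^2$ estimate}\label{secL2}

\subsection{Preliminaries}

We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on $d$, $m$, $p$ and, where it occurs, $\ep$.

It is enough to prove the upper bounds for continuous, compactly supported $f\geq0$. They pass to lower semicontinuous functions by monotone convergence. They then pass to Borel functions (with outer measure, if necessary), since every $f\geq0$ in $L^p$, $p<\infty$, has lower semicontinuous majorants of norm arbitrarily close to $\|f\|_p$. For Theorem \ref{th4} one approximates $E$ by open sets in the same way.

Let $M_s$ be the strong maximal operator, the supremum of the averages of $|f|$ over axis-parallel boxes centered at the point. It is dominated by a composition of one-dimensional Hardy--Littlewood operators, so it is bounded on $L^q$ for all $q>1$.

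Put $\Phi(y)=\sum_i|y_i|^m$. Let $\sigma^+$ be the restriction to $(0,\infty)^d$ of the surface measure of $S_m$ divided by $|\nabla\Phi|$. Since $|\nabla\Phi|$ is bounded above and below on $S_m$, the measure $\sigma_m$ is comparable to the sum of the $2^d$ reflections of $\sigma^+$. So in the upper bounds we may replace $\sigma_m$ by $\sigma^+$.

Fix a smooth even function $\chi$, equal to $1$ on $[-1,1]$, supported in $[-2,2]$ and nonincreasing on $[0,\infty)$. Set
$$\beta(u)=(\chi(u)-\chi(2u))\one_{(0,\infty)}(u),\qquad b(z)=\prod_{i=1}^d\beta(z_i).$$
Then $\beta$ is supported in $[1/2,2]$, and $\sum_{l\geq0}\beta(2^lu)=1$ for $0<u\leq1$. Next let $\omega_0=\chi$, let $\omega_j(\tau)=\chi(2^{-j}\tau)-\chi(2^{1-j}\tau)$ for $j\geq1$, and set
$$\psi_j(u)=\frac1{2\pi}\int e^{i\tau u}\omega_j(\tau)\,d\tau.$$
We have $|\psi_j(u)|\lesssim2^j(1+2^j|u|)^{-2}$. The partial sums
\begin{equation}\label{partial}
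\sum_{j\leq J}\psi_j(u)=2^J\psi_0(2^Ju)
\end{equation}
form an approximate identity.

For $l\in\Z_{\geq0}^d$ write $\|l\|=\sum_il_i$, $2^{-l}=(2^{-l_1},\dots,2^{-l_d})$ and $\Phi_l(z)=\Phi(2^{-l}\circ z)$. The surface $\{\Phi_l=1\}$ can meet the support of $b$ only if $l$ belongs to
$$\cL=\{l\in\Z_{\geq0}^d:\ \min_il_i\leq1+\log_2d\}.$$
For $l\in\cL$, fix an index $i(l)$ at which $l_i$ is smallest. Then $\partial\Phi_l/\partial z_{i(l)}\gtrsim1$ on the support of $b$.

Our signed annuli, and the corresponding averages, are
$$K_{j,l}(z)=\psi_j(\Phi_l(z)-1)\,b(z),\qquad A_{j,l,t}f(x)=\int f(x-t\circ z)K_{j,l}(z)\,dz.$$
Insert the partition of unity $\sum_l\prod_i\beta(2^{l_i}y_i)$, substitute $y=2^{-l}\circ z$, and use \eqref{partial} with the coarea formula. This gives
\begin{equation}\label{decomp}
\int f(x-t\circ y)\,d\sigma^+(y)=\sum_{l\in\cL}2^{-\|l\|}\sum_{j\geq0}A_{j,l,\,2^{-l}\circ t}f(x).
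\end{equation}

\begin{definition}
For a nonempty set $B\subset\{1,\dots,d\}$, let $\cT_B$ be the set of $t\in(0,\infty)^d$ such that $t_i/t_{i'}$ is an integer power of $2$ for all $i,i'\in B$. Put
$$M^B_{j,l}f=\sup_{t\in\cT_B}|A_{j,l,t}f|.$$
\end{definition}

The set $\cT_B$ is invariant under $t\mapsto2^{-l}\circ t$. \emph{If $B$ has one element, then $\cT_B$ is all of $(0,\infty)^d$.}

Clearly $|K_{j,l}|\lesssim2^jb$. Integrating first in $z_{i(l)}$, we also get $\|K_{j,l}\|_1\lesssim1$. Hence
\begin{equation}\label{trivial}
M^B_{j,l}f\lesssim2^jM_sf\qquad\text{and}\qquad\|M^B_{j,l}f\|_\infty\lesssim\|f\|_\infty.
\end{equation}

The goal of this section is the following estimate.

\begin{proposition}\label{propL2}
For $j\geq0$, $l\in\cL$ and $B\neq\emptyset$, set
$$Q^B_{j,l}=\prod_{i\in B}(1+2^{j-ml_i})^{-1/2}\prod_{i\notin B}(1+2^{j-ml_i})^{-1/4}.$$
Then $\|M^B_{j,l}f\|_2\lesssim2^j\,Q^B_{j,l}\,\|f\|_2$.
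\end{proposition}

\subsection{Pairwise overlaps and their sum}

Call a function \emph{admissible} if it has the form $a(w)=\beta(w/s)$ with $1\leq s<2$. Admissible functions are supported in $[1/2,4]$ and are uniformly bounded in $C^2(\R)$. For $\Lambda\in\R$, $t>0$ and admissible $a$, put
$$\kappa_{\Lambda,t,a}(u)=t^{-1}e^{i\Lambda|u/t|^m}a(u/t),\qquad u\in\R.$$

The next lemma plays the part of the bound on the intersection of two annuli in \cite[Lemma 5.1]{BS}. As there, the overlap is small when the centers are apart, whatever the radii.

\begin{lemma}\label{lemover}
There is an integer $\nu=\nu(m)\geq1$ with the following property. For every $\Lambda\in\R$ there are even functions $H_\Lambda,G_\Lambda\geq0$, nonincreasing on $(0,\infty)$, with
$$\|H_\Lambda\|_1\lesssim(1+|\Lambda|)^{-1/2},\qquad\|G_\Lambda\|_1\lesssim(1+|\Lambda|)^{-1},$$
such that for all $x\neq x'$ in $\R$, all $t,t'>0$ and all admissible $a,a'$, the overlap
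$$I=\int\kappa_{\Lambda,t,a}(x-y)\,\overline{\kappa_{\Lambda,t',a'}(x'-y)}\,dy$$
satisfies, with $T=\max\{t,t'\}$:
\begin{enumerate}
\item[(i)] $|I|\leq T^{-1}H_\Lambda((x-x')/T)$;
\item[(ii)] $|I|\leq T^{-1}G_\Lambda((x-x')/T)$, if $t/t'$ is an integer power of $2^\nu$.
\end{enumerate}
\end{lemma}

We postpone the proof to Section \ref{secproof}. To sum the overlaps we use a lemma that allows all $d$ scales to vary independently.

\begin{lemma}\label{lemsum}
Let $X\subset\R^d$ be measurable, and let $t:X\to(0,\infty)^d$ be measurable. Let $Uf(x)=\int K_x(y)f(y)\,dy$ for $x\in X$, where $K_x(y)=K^{(x)}(x-y)$ and $K^{(x)}$ depends measurably on $x$ and ranges over a finite set of bounded, compactly supported functions. Suppose that for almost every $(x,x')\in X^2$,
$$|\langle K_x,K_{x'}\rangle|\leq\prod_{i=1}^d\frac1{T_i}F_i\Big(\frac{x_i-x_i'}{T_i}\Big),\qquad T_i=\max\{t_i(x),t_i(x')\},$$
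where each $F_i\geq0$ is even, integrable, and nonincreasing on $(0,\infty)$. Then
$$\|Uf\|_{L^2(X)}\lesssim\prod_{i=1}^d\|F_i\|_1^{1/2}\,\|f\|_2.$$
\end{lemma}

\begin{proof}
Let $\varphi_r=(2r)^{-1}\one_{[-r,r]}$. We may take the $F_i$ left continuous on $(0,\infty)$, which only increases them. By the layer cake formula, $F_i=\int\varphi_r\,d\pi_i(r)$ away from $0$, for a positive measure $\pi_i$ on $(0,\infty)$ of mass $\|F_i\|_1$.

If $r\leq r'$ and $|u-u'|\leq r'$, then at least half of $[u-r,u+r]$ lies in $[u'-r',u'+r']$. Therefore, for all $r,r'>0$ and $u,u'\in\R$,
\begin{equation}\label{half}
\varphi_{\max\{r,r'\}}(u-u')\leq2\int\varphi_r(u-v)\varphi_{r'}(u'-v)\,dv.
\end{equation}
For $r\in(0,\infty)^d$, define
$$V_rf(x)=\int\prod_{i=1}^d\varphi_{r_it_i(x)}(x_i-y_i)\,f(y)\,dy,\qquad x\in X.$$
Since $|V_rf|\leq M_sf$, the operators $V_r$ and $V_r^*$ are bounded on $L^2$, uniformly in $r$. Applying \eqref{half} in each coordinate, we obtain for $g\in L^2(X)$
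\begin{align*}
\|U^*g\|_2^2&\leq\iint_{X^2}|g(x)|\,|g(x')|\,|\langle K_x,K_{x'}\rangle|\,dx\,dx'\\
&\leq2^d\int\big\|V_r^*|g|\big\|_2^2\,d\pi_1(r_1)\cdots d\pi_d(r_d)\lesssim\prod_{i=1}^d\|F_i\|_1\,\|g\|_2^2.
\end{align*}
The lemma follows by duality.
\end{proof}

\subsection{Proof of Proposition \ref{propL2}}

For $j=0$ the claim follows from \eqref{trivial}, so let $j\geq1$. Write $c_i=2^{-ml_i}$.

Since $A_{j,l,t}f(x)$ is continuous in $t$, it suffices to bound $x\mapsto A_{j,l,t(x)}f(x)$ in $L^2$, uniformly over measurable maps $t:\R^d\to\cT_B$ with finitely many values.

\medskip

{\bf Step 1: removing the common factor.}
By the definition of $\cT_B$ we can write $t(x)=s(x)\tilde t(x)$, where $1\leq s(x)<2$ and
$$\tilde t_i(x)=2^{n_i(x)},\quad n_i(x)\in\Z,\qquad\text{for all }i\in B.$$
Partition $\R^d$ into $\nu^{|B|}$ sets according to the residues modulo $\nu$ of the $n_i(x)$, $i\in B$. It is enough to work on one of these sets, say $X$.

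Fix $x\in X$ and abbreviate $s=s(x)$. In the integral defining $A_{j,l,t(x)}f(x)$ substitute $z=w/s$, and in the integral defining $\psi_j$ substitute $\tau=s^m\rho$. As $\Phi_l$ is homogeneous of degree $m$,
$$\tau(\Phi_l(z)-1)=\rho\,\Phi_l(w)-\rho s^m.$$
We get
$$A_{j,l,t(x)}f(x)=\frac{s^{m-d}}{2\pi}\int\omega_j(s^m\rho)\,e^{-i\rho s^m}\,U_\rho f(x)\,d\rho,$$
where
$$U_\rho f(x)=\int f(x-\tilde t(x)\circ w)\,e^{i\rho\Phi_l(w)}\,b(w/s(x))\,dw.$$
Taking absolute values,
\begin{equation}\label{triangle}
|A_{j,l,t(x)}f(x)|\lesssim\int_{2^{j-1-m}\leq|\rho|\leq2^{j+1}}|U_\rho f(x)|\,d\rho.
\end{equation}
The domain of integration does not depend on $x$, and $s(x)$ now appears in $U_\rho$ only through the amplitude.

\medskip

{\bf Step 2: the second moment.}
Fix $\rho$ as in \eqref{triangle}, and let $a_x(w)=\beta(w/s(x))$. The kernel of $U_\rho$ is the product
$$K_x(y)=\prod_{i=1}^d\kappa_{\rho c_i,\,\tilde t_i(x),\,a_x}(x_i-y_i).$$
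So $\langle K_x,K_{x'}\rangle$ is a product of $d$ overlaps of the kind in Lemma \ref{lemover}, with $\Lambda=\rho c_i$ in the $i$th one. For $i\notin B$ we use part (i). For $i\in B$ and $x,x'\in X$, the ratio $\tilde t_i(x)/\tilde t_i(x')$ is a power of $2^\nu$, and we use part (ii).

Hence Lemma \ref{lemsum} applies with the scales $\tilde t(x)$, with $F_i=G_{\rho c_i}$ for $i\in B$, and with $F_i=H_{\rho c_i}$ for $i\notin B$. It gives
$$\|U_\rho f\|_{L^2(X)}\lesssim\prod_{i\in B}(1+|\rho|c_i)^{-1/2}\prod_{i\notin B}(1+|\rho|c_i)^{-1/4}\,\|f\|_2\lesssim Q^B_{j,l}\|f\|_2.$$
Minkowski's inequality in \eqref{triangle} completes the proof.\qed

\subsection{Proof of Lemma \ref{lemover}}\label{secproof}

By symmetry we may assume $t\leq t'=T$. Put
$$\theta=t/t'\in(0,1],\qquad\Delta=(x'-x)/t'\neq0.$$
With $v=(x-y)/t$ and $w=w(v)=\theta v+\Delta$, we have
$$T\,I=\int_Ye^{i\Lambda P(v)}a(v)a'(w)\,dv,\qquad P(v)=v^m-w^m,$$
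where $Y$ is the interval on which both $v$ and $w$ lie in $[1/2,4]$. If $|\Delta|>4$ then $Y$ is empty. The amplitude $a(v)a'(w(v))$ is supported in $Y$ and is uniformly bounded in $C^2(\R)$. In particular $T|I|\lesssim1$.

\medskip

{\bf Part (i).}
We have
$$P'=m(v^{m-1}-\theta w^{m-1}),\qquad P''=m(m-1)(v^{m-2}-\theta^2w^{m-2}).$$
Consequently
\begin{equation}\label{identity}
\frac{w}{m-1}P''-\theta P'=m\,v^{m-2}(w-\theta v)=m\,v^{m-2}\Delta.
\end{equation}
So there is $c=c(m)>0$ such that $\max\{|P'|,|P''|\}\geq c|\Delta|$ on $Y$.

Next,
$$P'''=m(m-1)(m-2)\,v^{m-3}\big(1-\theta^3(w/v)^{m-3}\big),$$
and $w/v=\theta+\Delta/v$ is monotone. Thus $P'''$ changes sign at most once, and $Y$ is a union of at most two intervals on which $P''$ is monotone. Cut these according to the position of $P''$ relative to $0$ and $\pm c|\Delta|$. We obtain at most eight intervals. On each of them either $|P''|\geq c|\Delta|$, or $P'$ is monotone and $|P'|\geq c|\Delta|$.

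Van der Corput's lemma \cite[Chapter VIII, \S1.2]{St93} bounds the integral over such an interval by a constant times $|\Lambda\Delta|^{-1/2}$ or $|\Lambda\Delta|^{-1}$, respectively. Together with the trivial bound, this gives $T|I|\lesssim\min\{1,|\Lambda\Delta|^{-1/2}\}$. So (i) holds with
$$H_\Lambda(u)=C(1+|\Lambda|)^{-1/2}|u|^{-1/2}\,\one_{[-4,4]}(u).$$

\medskip

{\bf Part (ii).}
Choose $\nu$ with $2^{-\nu}\leq8^{1-m}/2$. By assumption, either $\theta=1$ or $\theta\leq2^{-\nu}$.

If $\theta=1$, then $P(v)=v^m-(v+\Delta)^m$. By the mean value theorem, $|P'|\gtrsim|\Delta|$ and $|P''|+|P'''|\lesssim|\Delta|$ on $Y$. Two integrations by parts and the trivial bound give $T|I|\lesssim(1+|\Lambda\Delta|)^{-2}$.

If $\theta\leq2^{-\nu}$, then $P'\geq m(2^{1-m}-\theta4^{m-1})\geq m2^{-m}$ and $|P''|\lesssim1$ on $Y$. One integration by parts and the trivial bound give $T|I|\lesssim(1+|\Lambda|)^{-1}$.

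So (ii) holds with
$$G_\Lambda(u)=C\big((1+|\Lambda u|)^{-2}+(1+|\Lambda|)^{-1}\big)\one_{[-4,4]}(u).$$
Both $H_\Lambda$ and $G_\Lambda$ have the required integrals.\qed

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{sec12}

Theorem \ref{th1} is the case $k=d-1$ of Theorem \ref{th2}, since then $N=(d+1)/2$, and $N>2$ means $d\geq4$. We keep $m$ general wherever this will be useful in Section \ref{sec3}.

\subsection{Interpolation}

Linearize the supremum and apply the Riesz--Thorin theorem to Proposition \ref{propL2} and \eqref{trivial}. We claim that for every $\ep>0$,
\begin{align}
\|M^B_{j,l}\|_{p\to p}&\lesssim2^{j(1+\ep)}\,(Q^B_{j,l})^{2/p'},&&1<p\leq2,\label{psmall}\\
\|M^B_{j,l}\|_{p\to p}&\lesssim(2^jQ^B_{j,l})^{2/p},&&2\leq p<\infty.\label{plarge}
\end{align}
The second bound is immediate. For the first, interpolate with the bound $C_q2^j$ on $L^q$, where $1<q<p$. This gives $2^j(Q^B_{j,l})^{\vartheta}$, and $\vartheta\to2/p'$ as $q\to1$. Since $Q^B_{j,l}\gtrsim2^{-jd/2}$, a suitable $q$ yields \eqref{psmall}.

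To sum over $l$ we use that, for $\gamma>0$,
\begin{equation}\label{lsum}
\sum_{n\geq0}2^{-n}(1+2^{j-mn})^{-\gamma}\leq C_m(1+j)\,2^{-j\min\{\gamma,1/m\}}.
\end{equation}
Indeed, a term with $n\leq j/m$ is at most $2^{-n-\gamma(j-mn)}$, whose exponent is affine in $n$, so it is at most $\max\{2^{-\gamma j},2^{-j/m}\}$. The other terms add up to $O(2^{-j/m})$.

\subsection{Boundedness}

Let $m=2$ and $B=\{k+1,\dots,d\}$. Every $t$ allowed in the definition of $\cM^{(k)}$ belongs to $\cT_B$. Suppose first that $N/(N-1)<p\leq2$, that is, $2\leq p'<N$.

We use \eqref{decomp} and \eqref{psmall}. Then we apply \eqref{lsum} with $\gamma=1/p'$ in the $d-k$ variables of $B$, and with $\gamma=1/(2p')$ in the other $k$ variables. In both cases $\gamma\leq1/2=1/m$. Since $(d-k)+k/2=N$, we find
$$\|\cM^{(k)}\|_{p\to p}\lesssim\sum_{j\geq0}\sum_{l\in\cL}2^{-\|l\|}\,\|M^B_{j,l}\|_{p\to p}\lesssim\sum_{j\geq0}(1+j)^d\,2^{j(1+\ep-N/p')}.$$
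The series converges for small $\ep$. As $N>2$, this includes $p=2$. The exponents $p>2$ follow by interpolation with the trivial bound on $L^\infty$.

\subsection{Unboundedness}

The following lemma finishes the proof.

\begin{lemma}\label{lemknapp}
Let $d\geq2$, $1<m<\infty$, $0\leq k\leq d-1$ and $N=d-k/2$. There is a compactly supported Borel function $f\geq0$ in $L^{N/(N-1)}$ such that for every $x\in[1,2]^d$,
$$\int f(x-t\circ y)\,d\sigma_m(y)=\infty$$
for some $t$ with $t_{k+1}=\dots=t_d$. All these $t$ lie in a fixed compact subset of $(0,\infty)^d$.
\end{lemma}

\begin{proof}
Let $V$ be the span of the vectors $e_i-e_d$, $1\leq i\leq k$. For $0<\delta<1$ put
$$R_\delta=\{u\in\R^d:\ \|u\|_2\leq\delta,\ \operatorname{dist}(u,V)\leq\delta^2\}.$$
Then $|R_\delta|\lesssim\delta^{k+2(d-k)}=\delta^{2N}$.

Given $x\in[1,2]^d$, set $t_i=r(x_i/x_d)^{(m-1)/m}$ for $i\leq k$ and $t_i=r$ for $i>k$, where $r$ is determined by $\sum_i(x_i/t_i)^m=1$. The surface $x-t\circ S_m$ passes through $0$, and it is smooth there, uniformly in $x$. Its normal at $0$ is $(x_i^{m-1}/t_i^m)_{i}$, which is orthogonal to $V$.

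So the tangent hyperplane at $0$ is an orthogonal sum $V\oplus W$, with $\dim W=d-1-k$. For a small constant $c>0$, the part of the surface near $0$ lying above $\{v+w:\|v\|_2\leq c\delta,\ \|w\|_2\leq c\delta^2\}$ is contained in $R_\delta$. Hence
$$\int\one_{R_\delta}(x-t\circ y)\,d\sigma_m(y)\gtrsim\delta^{k+2(d-1-k)}=\delta^{2N-2}.$$

Now take $f=\sum_{n\geq1}n^{-1}2^{n(2N-2)}\one_{R_{2^{-n}}}$. Its integral over the surface is $\gtrsim\sum1/n=\infty$. On the other hand, $f\lesssim n^{-1}2^{n(2N-2)}$ on $R_{2^{-n}}\setminus R_{2^{-n-1}}$. Therefore $\int f^{N/(N-1)}\lesssim\sum n^{-N/(N-1)}<\infty$.
\end{proof}

Since $f$ has compact support, it lies in $L^p$ for all $p\leq N/(N-1)$. For these $p$, the operator $\cM^{(k)}$ is thus not even of weak type $(p,p)$.

\section{Proof of Theorem \ref{th3}}\label{sec3}

\subsection{Boundedness}

For each $l\in\cL$ we choose $B=\{i(l)\}$, which imposes no restriction on $t$. Write $M_{j,l}$ and $Q_{j,l}$ for the corresponding $M^B_{j,l}$ and $Q^B_{j,l}$. Since $l_{i(l)}\leq1+\log_2d$,
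\begin{equation}\label{Qone}
Q_{j,l}\lesssim2^{-j/2}\prod_{i\neq i(l)}(1+2^{j-ml_i})^{-1/4}.
\end{equation}
Let $1<p<\infty$ and $\gamma=1/(2\max\{p,p'\})$. Both \eqref{psmall} and \eqref{plarge} then give
$$\|M_{j,l}\|_{p\to p}\lesssim2^{j(1/p+\ep)}\prod_{i\neq i(l)}(1+2^{j-ml_i})^{-\gamma}.$$
By \eqref{decomp} and \eqref{lsum},
$$\|\cM_m\|_{p\to p}\lesssim\sum_{j\geq0}(1+j)^{d-1}\,2^{j(1/p+\ep-(d-1)\min\{\gamma,1/m\})}.$$
This is finite for small $\ep$ provided that
$$\frac1p<\frac{d-1}m\qquad\text{and}\qquad\frac1p<(d-1)\gamma.$$
The first condition is $p>m/(d-1)$. For $p\leq2$, the second is $p>(d+1)/(d-1)$. For $p>2$, the second is $d>3$, which we have assumed. The case $p=\infty$ is trivial.

\subsection{Unboundedness}

Lemma \ref{lemknapp} with $k=d-1$ excludes $p\leq(d+1)/(d-1)$. Suppose now that $p_0=m/(d-1)>1$, and let
$$f(u)=|u_d|^{-1/p_0}\big(\log(1/|u_d|)\big)^{-1}\quad\text{if }\|u\|_2\leq1/2,\ u_d\neq0,$$
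with $f=0$ elsewhere. Then $f\in L^p$ for all $p\leq p_0$.

Write $x=(\bar x,x_d)$ and $y=(\bar y,y_d)$. Let $\|\bar x\|_2\leq1/8$ and $1\leq x_d\leq2$, and take $t=(1,\dots,1,x_d)$. For $y\in S_m$ close to $e_d$, the last coordinate of $x-t\circ y$ is $x_d(1-y_d)$, which is comparable to $\|\bar y\|_2^m$. Hence
$$f(x-t\circ y)\gtrsim\|\bar y\|_2^{-(d-1)}\big(\log(1/\|\bar y\|_2)\big)^{-1}.$$
This is not integrable near $0\in\R^{d-1}$, so $\cM_mf(x)=\infty$ on a set of positive measure.\qed

\section{Proof of Theorem \ref{th4}}\label{sec4}

Let $f$ be continuous and compactly supported, with $0\leq f\leq\one_E$. Fix an integer $J\geq0$, and split \eqref{decomp} at $j=J$.

By \eqref{partial}, the terms with $j\leq J$ add up to
$$\int f(x-t\circ y)\,2^J\psi_0\big(2^J(\Phi(y)-1)\big)\sum_{l\in\cL}\prod_i\beta(2^{l_i}y_i)\,dy.$$
In absolute value, this is at most a constant times
\begin{equation}\label{low}
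2^J\int_{[0,2]^d}f(x-t\circ y)\,dy\lesssim2^JM_sf(x).
\end{equation}

The terms with $j>J$ are bounded by $Z_Jf=\sum_{j>J}\sum_{l\in\cL}2^{-\|l\|}M_{j,l}f$, in the notation of Section \ref{sec3}. Because $m<4$, we have $\sum_n2^{-n}(1+2^{j-mn})^{-1/4}\lesssim2^{-j/4}$. So Proposition \ref{propL2} and \eqref{Qone} give
$$\|Z_Jf\|_2\lesssim\sum_{j>J}2^{j/2-j(d-1)/4}\|f\|_2\lesssim2^{-J(d-3)/4}|E|^{1/2}.$$

We recall the classical inequality
$$|\{M_sf>\lambda\}|\lesssim\int\frac{|f|}\lambda\Big(1+\log^+\frac{|f|}\lambda\Big)^{d-1},$$
see \cite{JMZ,Gu}. Combining it with Chebyshev's inequality, we get
\begin{equation}\label{two}
|\{\cM_mf>\alpha\}|\lesssim\Big(\frac{2^J}\alpha\big(\log(e2^J/\alpha)\big)^{d-1}+\frac{2^{-J(d-3)/2}}{\alpha^2}\Big)|E|.
\end{equation}

Put $L=(\log(e/\alpha))^{d-1}$. Since $\alpha L\lesssim1$, we can choose $J\geq0$ such that $2^{J(d-1)/2}$ is comparable to $(\alpha L)^{-1}$. Then $\log(e2^J/\alpha)\lesssim\log(e/\alpha)$, and both terms in \eqref{two} are
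$$\lesssim\alpha^{-\frac{d+1}{d-1}}L^{\frac{d-3}{d-1}}|E|.$$
This proves \eqref{eqend}.

If $\max_it_i\leq A\min_it_i$, then $M_s$ can be replaced in \eqref{low} by a constant, depending on $A$, times the Hardy--Littlewood operator. That operator is of weak type $(1,1)$, so the logarithm disappears from \eqref{two}. We conclude as before with $L=1$.\qed

\section{Limits of the method}\label{seclim}

Step 1 in the proof of Proposition \ref{propL2} is what makes the result sharp. Without it, only part (i) of Lemma \ref{lemover} would be available in each of the $d$ variables. For the Euclidean sphere the $L^2$ bound would then be $2^{-j(d-4)/4}$ instead of $2^{-j(d-3)/4}$, and we would only reach $p>d/(d-2)$, for $d\geq5$.

For $d=3$ our $L^2$ bound has no decay. So we do not reprove the theorems of \cite{CGY,HZ} in dimensions two and three, and we do not obtain Theorem \ref{th3} in those dimensions.

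Finally, the factorization of the overlaps uses that all the ellipsoids have the same principal directions. This restriction is needed in Theorem \ref{th1}, even when the eccentricity is fixed.

\begin{proposition}
Let $d\geq2$. There is a compactly supported $f\in L^2(\R^d)$ such that every $x$ with $0<\|x\|_2<1/2$ is the center of an ellipsoid of revolution, with axis ratio $\sqrt2$, on which $f$ is not integrable.
\end{proposition}

\begin{proof}
Put $q(y)=1-\|y\|_2^2$. Let $f=q^{-1/2}(\log(e/q))^{-1}$ where $q>0$, and $f=0$ elsewhere. Then $f\in L^2$.

As $f$ is radial, we may assume that $x=(\xi/2)e_1$ with $0<\xi<1$. The equation $q(y)=(y_1-\xi)^2$ can be rewritten as
$$2(y_1-\xi/2)^2+y_2^2+\dots+y_d^2=1-\xi^2/2,$$
so it defines an ellipsoid of the required kind centered at $x$. This ellipsoid crosses the hyperplane $y_1=\xi$ transversally. Near the crossing, $f$ is comparable on it to $|y_1-\xi|^{-1}(\log(1/|y_1-\xi|))^{-1}$, which is not integrable.
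\end{proof}

\end{document}
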